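\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\tH}{\widetilde{\mathcal H}}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\hn}{\mathsf n}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\li}{\operatorname{li}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\title{A prime geodesic theorem for moduli space\\ and its orbit closures}
\author{Claude}
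\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Fix $g\ge2$, and write $N(R)$ for the number of primitive oriented closed
Teichm\"uller geodesics of length at most $R$ in the moduli space $\cM_g$.
Eskin and Mirzakhani \cite{EM} proved that $N(R)\sim e^{hR}/hR$, with
$h=6g-6$. We obtain an error term with a power saving.

\begin{theorem}\label{thm:Mg}
There is $\kappa=\kappa(g)>0$ such that
\[
N(R)=\li(e^{hR})+O(e^{(h-\kappa)R}),\qquad \li(x)=\int_2^x\frac{dt}{\log t}.
\]
The same estimate holds for the number of pseudo-Anosov conjugacy classes of
translation length at most $R$, with the main term doubled when $g=2$.
\end{theorem}

This is a special case of a more precise formula. Let $\cH$ be a stratum of
Abelian or quadratic differentials, and let $\cN\subset\cH$ be any
$GL_2^+(\R)$-orbit closure, for instance a connected component of $\cH$. From
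now on $h=\dim_\C\cN$. Let $\mu$ be the affine probability measure on the unit
area locus $\cN_1$, and let $N_\cN(R)$ count the closed orbits $\gamma$ of the
Teichm\"uller flow on $\cN_1$ with least period $\ell(\gamma)\le R$. The
hyperbolic Laplacian along Teichm\"uller discs acts on
$L^2(SO(2)\backslash\cN_1,\mu)$. By a theorem of Avila and Gou\"ezel, its
spectrum below $7/64$ is a finite list of eigenvalues, which we write with
multiplicity as
\[
s_j(1-s_j),\qquad 1=s_0>s_1\ge\dots\ge s_n>7/8 .
\]

\begin{theorem}\label{thm:main}
For every stratum $\cH$ there is $\kappa=\kappa(\cH)>0$ such that, for every
orbit closure $\cN\subset\cH$,
\[
N_\cN(R)=\sum_{j}\li\big(e^{(h-2+2s_j)R}\big)+O(e^{(h-\kappa)R}).
\]
\end{theorem}

The implied constant depends on $\cN$, but $\kappa$ does not. The proof also
gives effective equidistribution. Lipschitz functions below refer to the metric
of \S\ref{sec:norm}.

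\begin{theorem}\label{thm:equi}
There is $\kappa'=\kappa'(\cN)>0$ such that, for bounded Lipschitz $F$ on
$\cN_1$,
\[
\sum_{\ell(\gamma)\le R}\int_\gamma F
=\frac{e^{hR}}{h}\int F\,d\mu+O(\|F\|_{Lip}\,e^{(h-\kappa')R}).
\]
\end{theorem}

One ingredient is a bound for closed orbits that stay near infinity.

\begin{theorem}\label{thm:thin}
For every $\epsilon>0$ there are a compact set $K\subset\cH_1$ and $\theta_0>0$
with the following property. In every orbit closure $\cN\subset\cH$, only
$O(e^{(h-1+\epsilon)R})$ closed orbits of length at most $R$ spend less than a
fraction $\theta_0$ of their time in $K$.
\end{theorem}

\subsection{Previous results}

Veech \cite{Ve} gave the first exponential bounds for $N(R)$. The asymptotic
formula of \cite{EM} was extended to components of strata by Eskin, Mirzakhani
and Rafi \cite{EMR} and Hamenst\"adt \cite{H1}, in both cases without an error
term. For components of strata, Theorem~\ref{thm:thin} is essentially in
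\cite{EM,EMR}, and Rached \cite{Ra} obtained bounds of this kind for orbit
closures of rank one. The asymptotic formula for general orbit closures is a
conjecture attributed in \cite{Ra} to Wright. Hamenst\"adt \cite[\S2]{H2}
remarks that her results on typical periodic orbits carry over to orbit
closures, but I know of no proof of the necessary non-escape of mass in that
generality. Theorem~\ref{thm:main} implies the conjecture.

For Teichm\"uller curves, Theorem~\ref{thm:main} is the classical formula of
Huber and Selberg \cite[Theorem 10.5]{Iw}. Avila and Gou\"ezel
\cite[\S1]{AG} anticipated a formula for all affine measures, with correction
terms coming from small eigenvalues. Power savings are known for other counting
problems, such as simple closed curves \cite{EMM2} and lattice points in
Teichm\"uller space \cite{AH}. These rest on exponential mixing \cite{AGY,AR}.

\head{Remarks.}
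\begin{itemize}
\item We compute a mollified trace of the flow in two ways. Closed orbits are
found by Margulis' method \cite{Ma}, and mollified traces are familiar from the
theory of Anosov flows \cite{GLP}. The spectral side is computed in $L^2$. The
secondary terms appear because small eigenfunctions are H\"older in the $L^2$
sense, also transversally to the $SL_2(\R)$-orbits, with an absolute exponent
(Lemma~\ref{lem:holder}).

\item The treatment of the thin part follows the plan of \cite{EM}: one uses a
net of polynomial size and cancels the local multiplicity of the mapping class
group. For a general orbit closure the difficulty is to construct the net. We do
this in the Appendix, using Filip's algebraicity theorem. Dozier \cite{Do}
earlier combined that theorem with degenerations to bound volumes.

\item If $2-2s_1<\kappa$, then $N_\cN(R)-\li(e^{hR})$ has the exact order
$e^{(h-2+2s_1)R}/R$. Hence a family of orbit closures in one stratum has a
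common power saving if and only if it has a uniform spectral gap.

\item We do not find the best $\kappa$. The proof gives
$\kappa=\frac13\min(\beta,\frac1{500h})$, where $\beta=\beta(\cH)$ is the
non-explicit contraction rate of \S\ref{sec:closing}. For the stratum of tori,
reaching every $\kappa<1$ is the open conjecture on the prime geodesic theorem
for the modular group; see \cite{Ac}.
\end{itemize}

\head{Notation.} Implied constants may depend on $\cN$, but never on $R$ or on
a base point. We write $A\approx B$ if $A=O(B)$ and $B=O(A)$, and $A=O^*(B)$ if
$A=O(R^CB)$ for some constant $C$. The norm $\|\cdot\|_{Lip}$ is the supremum
plus the Lipschitz constant.

\section{Background and notation}

\subsection{Orbit closures}

Let $\tH$ be the Teichm\"uller space of translation structures on a closed
surface $S$, with prescribed cone angles at a finite nonempty set $\Sigma$. The
period map $\tH\to H^1(S,\Sigma;\C)$ is a local biholomorphism. We write the
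periods of a point as $a+ib$ or $(a,b)$. Its area is $\la a,b\ra$, where
$\la\cdot,\cdot\ra$ is the intersection form of the absolute classes. A
subscript $1$ denotes area one. In $G=SL_2(\R)$ we use the rotations
$k_\vartheta$ and the flows
\[
g_t(a,b)=(e^ta,e^{-t}b),\qquad \hn_\xi(a,b)=(a+\xi b,b).
\]
An Abelian stratum is the quotient of $\tH$ by $\Gamma_0=\Mod(S,\Sigma)$. For a
stratum of squares, take $\Gamma_0=\Mod(S,\Sigma)\times\{\pm1\}$. Any other
quadratic stratum is described by orientation double covers: it is the quotient
of $\{x:\iota x=-x\}$ by the centralizer $\Gamma_0$ of the deck involution
$\iota$.

We use the following results of \cite{EM2,EMM,Fi}. (Marked points and quadratic
differentials reduce to the Abelian case through branched covers.) An orbit
closure $\cN$ is an irreducible algebraic variety. There are an $h$-dimensional
subspace $V\subset H^1(S,\Sigma;\R)$ and a component $\tN$ of the set of points
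with periods in $V\otimes\C$, such that the preimage of $\cN$ is the locally
finite union of the $\Gamma_0$-translates of $\tN$. Let $\Gamma$ be the
stabilizer of $\tN$ in $\Gamma_0$, modulo the finite subgroup acting trivially.
It acts on $V$ with determinant $\pm1$. The measure
$\mu(E)=\operatorname{Leb}((0,1)E)$ on $\tN_1$, suitably normalized, induces a
$G$-invariant ergodic probability measure on
\[
X=\tN_1/\Gamma .
\]
The map $X\to\cN_1$ has fibers of bounded size, and is bijective outside a
proper closed invariant set $\cS\subset\cN_1$. Every proper closed invariant
subset comes from finitely many orbit closures of smaller dimension.

We work on $X$ until \S\ref{sec:proofs}. For a function $f$ on $\tN_1$ put
$\bar f=\sum_{\phi\in\Gamma}f\circ\phi$, so that
$\int_X\bar f\,d\mu=\int f\,d\mu$.

\subsection{The norm of Avila, Gou\"ezel and Yoccoz}\label{sec:norm}

For $x\in\tH$ and $v\in H^1(S,\Sigma;\C)$, let
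\[
\|v\|_x=\sup_e\frac{|v(e)|}{|e|},\qquad \sys(x)=\min_e|e|,
\]
where $e$ runs over the saddle connections of $x$ and $|e|$ is flat length. Let
$d$ be the induced path metric on $\tN_1$, with balls $B(x,\xi)$. The group
$\Gamma$ and the rotations act by isometries, and $g_t$ is $e^{2|t|}$-Lipschitz.
The flows $g_t$ and $\hn_\xi$ have speed at most $1$. For real $u$ and $t\ge0$,
the definition gives
\begin{equation}\label{eq:mono}
\|e^{-t}u\|_{g_tx}\le\|u\|_x\le\|e^tu\|_{g_tx}.
\end{equation}
The functions $\log\sys(x)$ and $\log\|w\|_x$ are $1$-Lipschitz in $x$, and the
metric on $\tH$ is complete (\cite[\S2.2]{AGY}, \cite[\S5]{AG}). So if
$\|v\|_x<1$, the segment in direction $v$ lifts to a path from $x$ to a point
$x+v\in\tH$, and
\begin{equation}\label{eq:slow}
(1-\|v\|_x)\|w\|_x\le\|w\|_{x+v}\le(1-\|v\|_x)^{-1}\|w\|_x .
\end{equation}
If $x\in\tH_1$ and $u,w$ are real, then
\begin{equation}\label{eq:form}
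|\la u,w\ra|\le4\|u\|_x\|w\|_x .
\end{equation}
Indeed, if $\|u\|_x,\|w\|_x<1/2$, the areas of $x\pm(u+iw)$ are positive with
mean $1+\la u,w\ra$, and we may replace $w$ by $-w$.

\subsection{Contraction and recurrence}

The next lemma is a standard consequence of Forni's work; compare \cite{AG}.

\begin{lemma}\label{lem:contract}
For each $c>0$ there are $C,\beta_c>0$, depending only on $c$ and $\cH$, with
the following property. Suppose that $x=(a,b)\in\tH_1$ and that $g_{[0,t]}x$
spends time $\tau$ in $\{\sys\ge c\}$. If $u,w$ are real and
$\la u,b\ra=\la a,w\ra=0$, then
\[
\|e^{-t}w\|_{g_tx}\le Ce^{-\beta_c\tau}\|w\|_x,\qquad
\|u\|_x\le Ce^{-\beta_c\tau}\|e^tu\|_{g_tx}.
\]
\end{lemma}

\head{Proof.} By time reversal it is enough to treat $w$. The set
$K=\{\sys\ge c\}$ is compact modulo $\Mod(S,\Sigma)$. By \eqref{eq:mono} we may
assume that both endpoints lie in $K$. Since $\|e^{-t}a\|_{g_tx}\le e^{-2t}$, we
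may subtract $\la w,b\ra a$ and assume also that $\la w,b\ra=0$. Normalize
$\|w\|_x=1$. By \cite[\S2]{Fo}, the logarithmic derivative along the flow of the
Hodge norm of the absolute class of $w$ is at most $1$, and is at most $1-c'$
over $K$, for some $c'>0$.

Let $t'$ be a time with $g_{t'}x\in K$ that bisects the time spent in $K$. Then
$w=w_1+w_2$, where $w_2$ has zero absolute class and
\[
\|w_1\|_{g_{t'}x}=O(e^{t'-c'\tau/2}),\qquad \|w_2\|_{g_{t'}x}=O(e^{t'}).
\]
The mapping class group acts on classes such as $w_2$ through a finite group, so
$\|w_2\|_{g_tx}=O(e^{t'})$. Applying \eqref{eq:mono} to $w_1$ gives
$\|e^{-t}w\|_{g_tx}=O(e^{-c'\tau/2}+e^{t'-t})$, and $t-t'\ge\tau/2$. \qed

Suppose that $g_Tx=\phi x$ with $T>0$ and $\phi\in\Gamma_0$. We call the flow
line of $x=(a,b)$ an {\em axis} of $\phi$. By Lemma~\ref{lem:contract}, for
every real class $v$,
\begin{equation}\label{eq:limit}
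e^{-lT}\phi^lv\to\la v,b\ra a,\qquad e^{-lT}\phi^{-l}v\to\la a,v\ra b
\qquad(l\to\infty).
\end{equation}
In particular $\phi$ determines $T=T(\phi)$ and the lines $\R a$ and $\R b$.

Recurrence comes from the following estimate of Eskin--Masur \cite{EMa} and
Athreya \cite{At}, in the form given in \cite[\S6]{AG}.

\begin{theorem}\label{thm:EMA}
For each $\delta<1$ there are $p\ge1$ and $C$ such that $W=\max(1,\sys^{-p})$
satisfies, for all $x\in\tH_1$ and $t\ge0$,
\[
\int_0^1W(g_t\hn_\xi x)\,d\xi\le Ce^{-\delta t}W(x)+C .
\]
\end{theorem}

By invariance and Markov's inequality,
$\mu(W>L)\le\int_X\min(1,(Ce^{-\delta t}W+C)/L)\,d\mu$. Letting $t\to\infty$
gives
\begin{equation}\label{eq:tail}
\mu\{x\in X:\sys(x)<e^{-D}\}=O(e^{-D}).
\end{equation}

\subsection{The representation $L^2(X)$}

Let $\pi(g)F=F\circ g^{-1}$, and let $P_m$ project onto the vectors of weight
$m$ for $SO(2)$. The Laplace eigenvalue $s(1-s)$, with $1/2<s<1$, corresponds to
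a complementary series representation $\pi_s$.

\begin{theorem}[Avila--Gou\"ezel \cite{AG}]\label{thm:AG}
For each $s_*>1/2$, the part of $L^2(X)$ made of the $\pi_s$ with $s>s_*$ is a
finite direct sum of irreducible representations.
\end{theorem}

Let $Q_k$ project onto the orthogonal complement of the constants and of the
$\pi_s$ with $s>1-\frac1{2k}$, where $k\ge2$ is an integer. The matrix
coefficients of the remaining irreducible representations are in
$L^{2k+\epsilon}(G)$. So by \cite{CHH}, uniformly in $m$ and $m'$,
\begin{equation}\label{eq:CHH}
\|P_m\pi(g_t)P_{m'}Q_k\|=O\big((1+t)e^{-t/k}\big),\qquad t\ge0 .
\end{equation}

We need two standard facts about $\pi_s$; see \cite{Kn}. It can be realized on
even functions on $\R^2\setminus0$ that are homogeneous of degree $-2s$. The
functions $e^{2im\vartheta}$ then form an orthogonal basis, with
\begin{equation}\label{eq:model}
\|e^{2im\vartheta}\|^2=\frac{(1-s)_{|m|}}{(s)_{|m|}}\approx(1+|m|)^{1-2s},
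\end{equation}
where $(s)_m=s(s+1)\cdots(s+m-1)$. Its character at an element of trace
$2\cosh T$, $T\ge1$, is
\begin{equation}\label{eq:char}
\frac{\cosh((2s-1)T)}{\sinh T}=e^{-(2-2s)T}+O(e^{-T}).
\end{equation}

\section{Net points in an orbit closure}

\subsection{Uniform charts}

Fix $x_0=(a_0,b_0)\in\tN_1$, write $\|\cdot\|=\|\cdot\|_{x_0}$, and let
\[
E^+=\{u\in V:\la u,b_0\ra=0\},\qquad E^-=\{w\in V:\la a_0,w\ra=0\}.
\]
For $y=(u,w,s)\in E^+\times E^-\times\R$ put $|y|=\max(\|u\|,\|w\|,|s|)$. When
$|y|$ is small, identify $y$ with the point $x_0+v\in\tN_1$ whose periods are
\[
(a,b)=\Big(e^s(a_0+u),\ e^{-s}\frac{b_0+w}{1+\la u,w\ra}\Big).
\]
Conversely $e^s=\la a,b_0\ra$, $u=e^{-s}a-a_0$ and $w=b/\la a_0,b\ra-b_0$. By
\eqref{eq:slow} and \eqref{eq:form}, these formulas and their first two
derivatives obey absolute bounds. So we get a chart on a neighborhood of $0$ of
absolute size, in which:
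\begin{itemize}
\item $d(y,y')$ is comparable to $|y-y'|$, with absolute constants;
\item $g_t$ adds $t$ to $s$, and $k_\vartheta$ is $O(|\vartheta|)$-close to the
identity in $C^1$;
\item $d\mu=J\,dy$ with $J=J_0(1+\la u,w\ra)^{-h}$, where $J_0=J_0(x_0)$ and
$dy$ gives volume $1$ to $\{|y|\le1\}$.
\end{itemize}
The last item holds because Lebesgue measure on $V$ is a multiple of
$e^{hs}du\,ds$ in the coordinates $e^s(a_0+u)$, and similarly for $b$.

Fix an absolute constant $r_0$ much smaller than the size of the chart. Put
$r_1=r_0^2$, $r=r_0^3$ and $\Omega=\{|y|<r_0\}$. Define the multiplicity
\[
m(x_0)=\#\{\phi\in\Gamma:d(x_0,\phi x_0)\le r_0\}.
\]
A ball of radius $r_0$ is covered by $O(1)$ sets of diameter $r$. If $\phi x_0$
and $\phi'x_0$ lie in the same set, then $\phi^{-1}\phi'$ moves $x_0$ by at most
$r$. Therefore
\begin{equation}\label{eq:double}
\#\{\phi:d(x_0,\phi x_0)\le r\}\approx m(x_0).
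\end{equation}

\subsection{Choosing a net}

The following is a flat version of a lemma of Veech \cite{Ve}.

\begin{lemma}\label{lem:veech}
There is $C_0\ge1$ such that $\sys\ge e^{-C_0(T+1)}$ along every closed orbit of
length $T$.
\end{lemma}

\head{Proof.} Let $g_Tx=\phi x$, and let $H_\xi\subset H_1(S,\Sigma;\R)$ be
spanned by the saddle connections of $x$ of length at most $\xi$. Up to sign,
$\phi$ permutes the saddle connections and changes their holonomy by
$g_T^{\pm1}$. Thus $\phi H_\xi\subset H_{e^T\xi}$. Also no saddle connection is
horizontal or vertical, since its iterates would be arbitrarily short. Counting
dimensions, we find $\xi=e^{jT}\sys(x)$, with $0\le j<\dim H_1(S,\Sigma;\R)$,
for which $H_\xi=H_{e^T\xi}$. This space is nonzero and $\phi$-invariant.

Let $Y$ be the complement of a metric neighborhood of $\Sigma$ of generic radius
between $\xi$ and $2\xi$. Intersection with a closed curve in $Y$ defines a class
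$v\in H^1(S,\Sigma;\R)$ that vanishes on $H_\xi$. By \eqref{eq:limit}, so do
$\la v,b\ra a$ and $\la a,v\ra b$. Neither $a$ nor $b$ vanishes on $H_\xi$, so
$\la v,b\ra=\la a,v\ra=0$. This says that the curve has zero holonomy.

Hence the Abelian differential $\omega$ of $x$ has a primitive $f$ on $Y$, and
the area of $Y$ is $|\frac12\int_{\partial Y}f\bar\omega|$. On each boundary
curve we may subtract a constant from $f$, so this area is at most the square of
the length of $\partial Y$, which is $O(\xi^2)$. The complement of $Y$ also has
area $O(\xi^2)$. So $\xi$ is bounded below. \qed

\begin{proposition}\label{prop:net}
For $D\ge1$, the set $\{\sys\ge e^{-D}\}\subset X$ is covered by the images of
$O(D^{h-1})$ balls of radius $r$.
\end{proposition}

The proof is in the Appendix. Given $R\ge1$, apply the proposition with
$D=C_0(R+2)$. Let $x_i$ be the centers, and $m_i=m(x_i)$. Take uniformly
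Lipschitz functions $0\le\zeta_i\le1$ that equal $1$ on $B(x_i,2r)$ and vanish
outside $B(x_i,3r)$. By \eqref{eq:double}, $\bar\zeta_i/m_i\ge c>0$ on
$B(x_i,r)$, and $\|\bar\zeta_i/m_i\|_{Lip}=O(1)$. Set
\[
f_i=\frac{\zeta_i/m_i}{\max(c,\sum_l\bar\zeta_l/m_l)} .
\]
There are $O^*(1)$ of these functions, and
\begin{equation}\label{eq:partition}
\|f_i\|_{Lip}=O^*(1/m_i),\qquad \sum_i\bar f_i\le1,\qquad
\sum_i\bar f_i=1\ \text{ on }\{\sys\ge e^{-D}\}.
\end{equation}
By Lemma~\ref{lem:veech}, the last set contains every closed orbit of length at
most $R+1$.

By \eqref{eq:limit}, at most one axis of a given $\phi$ meets a chart $\Omega$,
and it does so in a segment $\{(u^*,w^*,s)\}$. For $f$ supported in $\Omega$ and
any function $\varphi$ of bounded support,
\begin{equation}\label{eq:unfold}
\sum_\gamma\sum_{l\ge1}\varphi(l\ell(\gamma))\int_\gamma\bar f
=\sum_{\phi}\varphi(T(\phi))\int_{\operatorname{axis}(\phi)}f .
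\end{equation}
Here $\gamma$ runs over any set of closed orbits in $X$, and $\phi$ over the
elements whose axis meets $\Omega$ and projects into that set. To see this, let
$e$ be the order of the pointwise stabilizer of a lift of $\gamma$. Then
$\int_\gamma\bar f$ is $e$ times the integral of $f$ over all lifts, and each
lift is an axis of exactly $e$ elements with $T=l\ell(\gamma)$.

\section{Geodesics in the thin part}\label{sec:thin}

Fix $0<\delta<1$. The next lemma is a version of the large deviation argument of
\cite{At} that is uniform in the base point.

\begin{lemma}\label{lem:LD}
There are $c_1,\theta>0$, depending only on $\cH$ and $\delta$, with the
following property. Let $Z(x_0,t)$ be the set of $y\in B(x_0,r_0)$ such that
$\sys(g_ty)\le3\sys(x_0)$ and $g_{[0,t]}y$ spends time at most $\theta t$ in
$\{\sys\ge c_1\}$. Then $\mu(Z(x_0,t))=O(e^{-\delta t}J_0)$.
\end{lemma}

\head{Proof.} Take $\delta<\delta'<1$. By Theorem~\ref{thm:EMA}, used with an
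exponent larger than $\delta'$, there are $\tau\ge1$ and $C_1\ge1$ such that
\[
\frac1{r_0}\int_0^{r_0}W(g_\tau\hn_\xi y)\,d\xi
\le\tfrac12e^{-\delta'\tau}W(y)+C_1 .
\]
Let $\xi_j$ be independent and uniform in $[0,r_0]$. Put $y_0=y$,
$y_j=g_\tau\hn_{\xi_j}y_{j-1}$ and $l=\lfloor t/\tau\rfloor$. Let
$K_0=\{W\le2C_1e^{\delta'\tau}\}$. One step multiplies the expectation of $W$ by
at most $e^{-\delta'\tau}$ outside $K_0$, and by at most $1+C_1$ inside. So if
$\nu=\#\{0\le j<l:y_j\in K_0\}$ and $\Lambda=(1+C_1)e^{\delta'\tau}$, then
\begin{equation}\label{eq:mart}
\mathbb E\big[W(y_l)\Lambda^{-\nu}\big]\le e^{-\delta'l\tau}W(y).
\end{equation}
Put $\xi=\sum_{j=1}^le^{-2(j-1)\tau}\xi_j\in[0,2r_0]$. The relation
$g_\tau\hn_{\xi}g_{-\tau}=\hn_{e^{2\tau}\xi}$ shows that $g_{j\tau}\hn_\xi y$ is
within $2r_0$ of $y_j$ for $0\le j\le l$. Choose $c_1$ so that $\sys\ge c_1$
within distance $\tau+1$ of $K_0$.

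If $\hn_\xi y\in Z(x_0,t)$, then $y\in B(x_0,3r_0)$, $\nu\tau\le\theta t$ and
$W(y)=O(W(y_l))$. By \eqref{eq:mart}, for each $y$ this event has probability
$O(\Lambda^{\theta t/\tau}e^{-\delta't})$, which is $O(e^{-\delta t})$ for small
$\theta$. Integrate over $y\in B(x_0,3r_0)$ and use the invariance of $\mu$
under $\hn_\xi$. \qed

Call a closed orbit, or an axis above it, {\em thin} if it spends at most a
fraction $\theta/2$ of its time in $\{\sys\ge c_1/2\}$.

\begin{lemma}\label{lem:upper}
For $t\ge1$, the number of $\phi\in\Gamma$ with $T(\phi)\in[t,t+r]$ and with an
axis meeting $B(x_0,r_1)$ is $O(m(x_0)e^{ht})$. The number for which this axis
is thin is $O(m(x_0)e^{(h-\delta)t})$.
\end{lemma}

\head{Proof.} Let $x\in B(x_0,r_1)$ lie on the axis, and let $T=T(\phi)$.
Consider the points
\[
x+(e^{-T}\phi u,w),\qquad u,w\in V,\quad\|u\|_x,\|w\|_x<r_1 .
\]
Since $\|\phi u\|_{g_Tx}=\|u\|_x$, \eqref{eq:mono} shows that the image of
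$(e^{-T}\phi u,w)$ under $g_\tau$ has norm at most $2r_1$ at $g_\tau x$, for
$0\le\tau\le T$. In particular these points have area $1+O(r_1)$. Rescale them
to area one, and call the resulting set $A_\phi$. Since $|\det\phi|=1$, we have
$\mu(A_\phi)\ge ce^{-hT}J_0$ for a constant $c>0$.

Each $y\in A_\phi$ satisfies $d(g_\tau y,g_\tau x)=O(r_1)$ for $0\le\tau\le T$.
So $y\in B(x_0,r_0)$ and $d(g_ty,\phi x_0)<r_0/2$. Hence a point lies in at most
$m(x_0)$ of the sets $A_\phi$, which gives the first bound. If the axis is thin,
then $A_\phi\subset Z(x_0,t)$, and Lemma~\ref{lem:LD} gives the second. \qed

\begin{corollary}\label{cor:thin}
There are $O^*(e^{hR})$ closed orbits of length at most $R$ in $X$, and
$O^*(e^{(h-\delta)R})$ of them are thin.
\end{corollary}

\head{Proof.} Apply \eqref{eq:unfold} to each $f_i$, with $\varphi$ the
indicator of $[1,R]$. Each $\phi$ contributes $O^*(1/m_i)$, so
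Lemma~\ref{lem:upper} bounds the total length of the orbits in question with
$\ell(\gamma)\ge1$. There are finitely many shorter orbits, because they meet
finitely many charts and $\Gamma$ acts properly. \qed

\section{A closing lemma}\label{sec:closing}

In this section and the next, $c_1$ and $\theta$ are the constants for
$\delta=1/2$. Put $\beta=\theta\beta_{c_1/2}/2$, with $\beta_c$ as in
Lemma~\ref{lem:contract}. This number depends only on $\cH$.

Fix $x_0$ and a large $R$. Call $\phi\in\Gamma$ {\em good} if
$g_{t_1}y_1=\phi y_1'$ for some $y_1,y_1'\in B(x_0,4r)$ and $|t_1-R|\le r$, such
that $g_{[0,t_1]}y_1$ spends time at least $\theta t_1/2$ in
$\{\sys\ge c_1/2\}$.

\begin{lemma}[Closing lemma]\label{lem:closing}
Let $\phi$ be good. There are smooth maps $\Phi^\pm$ from the ball of radius
$r_0$ in $E^\pm$ to $E^\pm$, and a smooth function $\lambda$ on this ball in
$E^+$, with the following properties.
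\begin{itemize}
\item[\rm(a)] $\Phi^\pm$ and $\lambda$ take values of size $O(r)$. Moreover
$D\Phi^\pm=O(e^{-\beta R})$ and $D\lambda=O(1)$.
\item[\rm(b)] Points $y=(u,w,s)$ and $y'=(u',w',s')$ of $\Omega$ satisfy
$g_ty=\phi y'$ if and only if
\[
u=\Phi^+(u'),\qquad w'=\Phi^-(w),\qquad t=t_1+\lambda(u')+s'-s .
\]
\item[\rm(c)] $|\det D\Phi^+(u')|=e^{-h(t_1+\lambda(u'))}$.
\end{itemize}
Consequently $\phi$ has the axis $\{(u^*,w^*,s)\}$, where $u^*,w^*=O(r)$ are the
fixed points of $\Phi^\pm$, and $T(\phi)=t_1+\lambda(u^*)$.
\end{lemma}

\head{Proof.} Write $y_1=(a_1,b_1)$ and $y_1'=(a_1',b_1')$. Consider the linear
maps $L=e^{-t_1}\phi$ and $M=e^{-t_1}\phi^{-1}$ of $V$. We have $La_1'=a_1$ and
$Mb_1=b_1'$. Apply Lemma~\ref{lem:contract} to $L(v-\la v,b_1'\ra a_1')$ and to
$v-\la a_1,v\ra b_1$. This gives
\begin{equation}\label{eq:rankone}
Lv=\la v,b_1'\ra a_1+O(e^{-\beta R}\|v\|),\qquad
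Mv=\la a_1,v\ra b_1'+O(e^{-\beta R}\|v\|).
\end{equation}
Define $\Phi^\pm$ and $\lambda$ by
\[
L(a_0+u')=e^{\lambda(u')}(a_0+\Phi^+(u')),\qquad
M(b_0+w)\in\R_+(b_0+\Phi^-(w)).
\]
The normalizing factors $\la L(a_0+u'),b_0\ra$ and $\la a_0,M(b_0+w)\ra$ are
$1+O(r)$. Without the error terms in \eqref{eq:rankone}, the maps $\Phi^\pm$
would be constants of size $O(r)$. This proves (a).

The equations in (b) say exactly that $g_ty$ and $\phi y'$ have the same
periods; the scale of the imaginary part is fixed by the area. Their solutions
form a connected set, parametrized by $(u',w,s,s')$, and $g_ty=\phi y'$ holds at
one solution. The period map is a local homeomorphism, so $g_ty=\phi y'$ holds
at all of them.

Finally, $L$ multiplies the measure $e^{hs}du\,ds$ by $e^{-ht_1}$ and acts by
$(u',s')\mapsto(\Phi^+(u'),s'+\lambda(u'))$. This gives (c). \qed

By Lemma~\ref{lem:upper}, there are $O(m(x_0)e^{hR})$ good elements.

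\section{A trace formula}

Fix $0<\eta\le\min(\beta,\frac1{500h})$. For large $R$ put $\sigma=e^{-\eta R}$
and $\rho=\sigma^{40}$. Then
\begin{equation}\label{eq:scales}
e^{-\beta R}\le\sigma,\qquad \rho^{-2h}\sigma^{-2}e^{-R/5}\le\sigma .
\end{equation}

\subsection{Smoothing operators}

In the chart at $x_i$, let $\chi_0$ be the uniform probability density on
$\{|z|\le\rho/2\}$, and let $\chi=\chi_0*\chi_0$. For $F\in L^2(X)$, viewed as a
function on $\tN_1$, define
\[
\cK F=\sum_i\cK_iF,\qquad \cK_iF=\overline{f_i\cdot(\chi*F)} .
\]

\begin{lemma}\label{lem:K}
The operator $\cK$ has norm $O^*(1)$ and trace norm $O^*(\rho^{-2h})$. For
Lipschitz $F$ we have $\|(\cK-1)F\|_2=O(\rho\|F\|_{Lip})$. For bounded $F$ and
$g\in G$,
\begin{equation}\label{eq:trace}
\tr(F\cK_i\pi(g))=\sum_{\phi\in\Gamma}\int(Ff_i)(y)\,
\frac{\chi(\phi^{-1}gy-y)}{J(\phi^{-1}gy)}\,d\mu(y),
\end{equation}
where the integrand is zero unless $\phi^{-1}gy$ lies in the chart.
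\end{lemma}

\head{Proof.} The map $f\mapsto\bar f$ from $L^2(B(x_i,4r))$ to $L^2(X)$ has
norm at most $m_i^{1/2}$, as does its adjoint. Since $f_i=O^*(1/m_i)$, we get
$\|\cK_i\|=O^*(1)$. Next, $\cK_i$ is the integral over $z$ of the rank one
operators $\la\cdot,\bar q_z\ra\bar p_z$, where
\[
p_z(y)=f_i(y)\chi_0(y-z),\qquad q_z(y)=\chi_0(y-z)/J(y).
\]
The factors $m_i$ and $J_0$ cancel in $\|\bar p_z\|_2\|\bar q_z\|_2$, which is
therefore $O^*(\rho^{-2h})$. This bounds the trace norm. Integrating the traces
of the rank one operators gives \eqref{eq:trace}. Finally,
$|\cK F-F\sum\bar f_i|=O(\rho\|F\|_{Lip})$ pointwise, and $\sum\bar f_i=1$
outside a set of measure $O(e^{-R})$ by \eqref{eq:tail}. \qed

Let $\alpha(\vartheta)=\sigma^{-1}\alpha_0(\vartheta/\sigma)$, where $\alpha_0$
is a fixed smooth probability density supported in $[-1,1]$. Then
\begin{equation}\label{eq:alpha}
A=\int\alpha(\vartheta)\pi(k_\vartheta)\,d\vartheta=\sum_m\hat\alpha(m)P_m,
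\qquad\sum_m|\hat\alpha(m)|(1+|m|)^p=O(\sigma^{-1-p})
\end{equation}
for fixed $p\ge0$. For $\varphi\in C_c^\infty(R-r,R+r)$ put
\[
U_\varphi=\int\varphi(t)\,A\pi(g_t)A\,dt .
\]

\subsection{The geometric side}

\begin{proposition}\label{prop:geom}
For bounded Lipschitz $F$ on $X$,
\[
\tr(F\cK U_\varphi)=\sum_\gamma\sum_{l\ge1}\varphi(l\ell(\gamma))
e^{-hl\ell(\gamma)}\int_\gamma F+O^*(\sigma\|\varphi\|_{Lip}\|F\|_{Lip}).
\]
\end{proposition}

\head{Proof.} Normalize both norms to be $1$. Fix $i$ and
$|\vartheta_1|,|\vartheta_2|\le\sigma$, and write $x_0=x_i$, $m=m_i$, $f=Ff_i$.
By \eqref{eq:trace} and the invariance of $\mu$,
\[
\int\varphi(t)\tr\big(F\cK_i\pi(k_{\vartheta_1}g_tk_{\vartheta_2})\big)dt
=\sum_\phi I_\phi,
\]
where, with $y'=\phi^{-1}g_ty$,
\[
I_\phi=\iint\varphi(t)f(k_{-\vartheta_2}y)\,
\frac{\chi(k_{\vartheta_1}y'-k_{-\vartheta_2}y)}{J(k_{\vartheta_1}y')}\,
d\mu(y)\,dt .
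\]
The integrand vanishes unless $y,y'\in B(x_0,4r)$. In view of
\eqref{eq:partition} and \eqref{eq:unfold}, it suffices to prove
\begin{equation}\label{eq:goal}
\sum_\phi I_\phi=\sum_\phi I^*_\phi+O^*(\sigma),\qquad
I_\phi^*=\varphi(T(\phi))e^{-hT(\phi)}\int_{\operatorname{axis}(\phi)}f .
\end{equation}
Here $I^*_\phi=0$ if $\phi$ has no axis through the chart.

\head{Step 1.} Consider the elements that are not good. If $(y,t)$ contributes
to such an $I_\phi$, then $y\in Z(x_0,t)$. A given $(y,t)$ contributes to at
most $m$ elements, and the integrand is $O^*(m^{-1}\rho^{-2h}J_0^{-1})$. By
Lemma~\ref{lem:LD}, these $I_\phi$ sum to $O^*(\rho^{-2h}e^{-R/2})=O^*(\sigma)$.
If $\phi$ is not good and $I_\phi^*\ne0$, then its axis is thin. By
Lemma~\ref{lem:upper}, these $I_\phi^*$ sum to $O^*(e^{-R/2})$.

\head{Step 2.} Let $\phi$ be good, and write $T=T(\phi)$. Use
Lemma~\ref{lem:closing} to parametrize $(y,y',t)$ by $(u',w,s',s)$. Then
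\[
d\mu(y)\,dt=J(y)\,e^{-h(t_1+\lambda(u'))}\,du'\,dw\,ds'\,ds .
\]
Fix $|s|<r_0/4$, and consider on $\{|(u',w,s')|<r_0/2\}$ the map
\[
(u',w,s')\mapsto z=k_{\vartheta_1}(u',\Phi^-(w),s')
-k_{-\vartheta_2}(\Phi^+(u'),w,s).
\]
Its derivative is $\operatorname{diag}(I,-I,1)+O(\sigma)$, and its value at
$(u^*,w^*,s)$ is $O(\sigma)$. So it is injective with Jacobian $1+O(\sigma)$ in
absolute value. Its image contains the support of $\chi$, whose preimage lies
within $O(\sigma)$ of $(u^*,w^*,s)$. On that preimage, $y$ and $y'$ are within
$O(\sigma)$ of $(u^*,w^*,s)$, and both $t$ and $t_1+\lambda(u')$ equal
$T+O(\sigma)$. Changing variables to $z$ and using $\int\chi=1$, we obtain
\[
I_\phi=e^{-hT}\Big(\varphi(T)\int f(u^*,w^*,s)\,ds+O^*(\sigma/m)\Big)
=I_\phi^*+O^*(e^{-hR}\sigma/m).
\]
There are $O(me^{hR})$ good elements, so \eqref{eq:goal} follows. \qed

\subsection{The spectral side}

Write $1=\Pi_0+\Pi_1+\dots+\Pi_n+Q_4$. Here $\Pi_0$ projects onto the constants,
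and $\Pi_j$ onto a copy of $\pi_{s_j}$. The operator $\cK$ does not commute with
$G$, so we must show that it almost fixes the vectors of these representations.

\begin{lemma}\label{lem:holder}
Let $1\le j\le n$, and let $e_m$ be a unit vector of weight $2m$ in the range of
$\Pi_j$. Then $\|(\cK-1)e_m\|_2=O^*((1+|m|)^{1/2}\rho^{1/16})$.
\end{lemma}

\head{Proof.} Write $s=s_j$. Define $t$ by $e^{-12t/5}=\rho$, and put
$L=\cosh^2t$. If $|m|+1>L$, the claim follows from $\|\cK\|=O^*(1)$. So assume
$|m|+1\le L$.

We first bound $c_m=\la\pi(g_t)e_0,e_m\ra$ from below. In the model
\eqref{eq:model}, $\pi(g_t)e_0$ is the function
$L^{-s}|1-e^{2i\vartheta}\tanh t|^{-2s}$. Its coefficient of $e^{2im\vartheta}$
is
\[
L^{-s}\sum_{l\ge0}\frac{(s)_l\,(s)_{l+|m|}}{l!\,(l+|m|)!}(\tanh t)^{2l+|m|}.
\]
All terms are positive. Since $(s)_l/l!\approx(l+1)^{s-1}$ and $\tanh^2t=1-1/L$,
each term with $l\le L$ is at least $cL^{2s-2}$. So the coefficient is at least
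$cL^{s-1}$. As $s>7/8$, \eqref{eq:model} gives
\[
|c_m|\ge c'(1+|m|)^{-1/2}e^{-t/4}.
\]

By Theorem~\ref{thm:AG}, the range of $P_0(1-Q_2)$ is finite dimensional. Bounded
Lipschitz functions are dense in $L^2(X)$, so their projections fill this range.
Hence there is a fixed bounded Lipschitz $F$ with $P_0F=e_0+Q_2P_0F$. By
\eqref{eq:CHH}, the function $F_m=c_m^{-1}P_{2m}\pi(g_t)P_0F$ satisfies
\[
\|F_m-e_m\|_2=O(|c_m|^{-1}e^{-2t/5}),\qquad
\|F_m\|_{Lip}=O(|c_m|^{-1}e^{2t}).
\]
Lemma~\ref{lem:K} now gives
\[
\|(\cK-1)e_m\|_2=O^*\big((1+|m|)^{1/2}(e^{-3t/20}+\rho e^{9t/4})\big),
\]
and both terms in the last bracket equal $\rho^{1/16}$. \qed

\begin{proposition}\label{prop:spec}
We have
\[
\tr(\cK U_\varphi)=\sum_j\int\varphi(t)e^{-(2-2s_j)t}\,dt
+O^*(\sigma\|\varphi\|_\infty).
\]
\end{proposition}

\head{Proof.} Normalize $\|\varphi\|_\infty=1$. The constants contribute
$\int\varphi\cdot\int\sum\bar f_i\,d\mu=\int\varphi+O(e^{-R})$. By \eqref{eq:CHH}
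and \eqref{eq:alpha}, $\|U_\varphi Q_4\|=O(\sigma^{-2}e^{-R/5})$. So
$\tr(\cK U_\varphi Q_4)=O^*(\sigma)$, by Lemma~\ref{lem:K} and
\eqref{eq:scales}.

Let $j\ge1$. By Lemma~\ref{lem:holder}, the trace norm of $(\cK-1)A\Pi_j$ is at
most
\[
\sum_m|\hat\alpha(2m)|\,\|(\cK-1)e_m\|_2=O^*(\sigma^{-3/2}\rho^{1/16})
=O^*(\sigma).
\]
Thus $\tr(\cK U_\varphi\Pi_j)=\tr(U_\varphi\Pi_j)+O^*(\sigma)$. Now $U_\varphi$
is given by a smooth compactly supported density on $G$, so
$\tr(U_\varphi\Pi_j)$ is the integral of the character \eqref{eq:char} against
this density. The matrix $k_{\vartheta_1}g_tk_{\vartheta_2}$ has trace
$2\cosh t\cos(\vartheta_1+\vartheta_2)=2\cosh(t+O(\sigma^2))$. Therefore
$\tr(U_\varphi\Pi_j)=\int\varphi(t)e^{-(2-2s_j)t}dt+O(\sigma)$. \qed

\section{Proofs of the theorems}\label{sec:proofs}

\head{Proof of Theorem~\ref{thm:main}.} Take $\eta=\min(\beta,\frac1{500h})$ and
$\kappa=\eta/3$. Since $h\le\dim\cH$, this is bounded below in terms of $\cH$
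alone. Put $h_j=h-2+2s_j$.

Let $I\subset[R-r/2,R+r/2]$ be an interval. Choose smooth functions
$\varphi^-\le e^{ht}1_I\le\varphi^+$ that agree outside the
$\sigma^{1/2}$-neighborhood of $\partial I$, with supremum $O(e^{hR})$ and
Lipschitz constant $O(e^{hR}\sigma^{-1/2})$. Propositions \ref{prop:geom} and
\ref{prop:spec}, with $F=1$, give for the closed orbits in $X$
\[
\sum_{l\ell(\gamma)\in I}\ell(\gamma)
=\sum_j\int_Ie^{h_jt}\,dt+O^*(e^{(h-\eta/2)R}).
\]
Sum this over intervals that tile $[R_0,R]$, for a fixed large $R_0$. By
Corollary~\ref{cor:thin}, the terms with $l\ge2$ contribute $O^*(e^{hR/2})$, and
$h/2\le h-1$. Hence
\[
\sum_{\ell(\gamma)\le R}\ell(\gamma)=\sum_j\frac{e^{h_jR}}{h_j}
+O(e^{(h-\kappa)R}).
\]
Partial summation gives the asserted formula on $X$.

It remains to pass to $\cN_1$. We use induction on $h$; if $h=2$, then $\cS$ is
empty. By the inductive hypothesis, $\cS$ contains $O(e^{(h-1)R})$ closed orbits
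of length at most $R$. The same bound holds for its preimage in $X$, since the
fibers are bounded and projection does not increase periods. All other closed
orbits of $X$ and $\cN_1$ correspond bijectively, with equal lengths. \qed

\head{Proof of Theorem~\ref{thm:equi}.} Adding a constant, we may assume
$F\ge0$. By Theorem~\ref{thm:AG}, $Q_k=1-\Pi_0$ for some $k$. Choose $\eta$ so
small that also $\rho^{-2h}\sigma^{-2}e^{-R/k}\le\sigma$. The first paragraph of
the proof of Proposition~\ref{prop:spec} then gives
\[
\tr(F\cK U_\varphi)=\int\varphi\int F\,d\mu
+O^*(\sigma\|\varphi\|_\infty\|F\|_\infty).
\]
Combine this with Proposition~\ref{prop:geom}, and remove the smoothing and the
set $\cS$ as above. \qed

\head{Proof of Theorem~\ref{thm:thin}.} Apply Corollary~\ref{cor:thin} with
$\delta>1-\epsilon$. Take $K=\{\sys\ge c_1/2\}$ and $\theta_0=\theta/2$. The
orbits in $\cS$ add only $O(e^{(h-1)R})$. \qed

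\head{Proof of Theorem~\ref{thm:Mg}.} Oriented closed geodesics in $\cM_g$ are
the closed orbits of the flow on unit area quadratic differentials. That space
has finitely many stratum components, and each is an orbit closure by
ergodicity. The principal stratum is connected of dimension $6g-6$, and the
others have smaller dimension. Apply Theorem~\ref{thm:main} to each, and decrease
$\kappa$ to absorb the terms with $j\ge1$.

A pseudo-Anosov conjugacy class determines a pair $(\gamma,l)$, with translation
length $l\ell(\gamma)$, and boundedly many classes give the same pair. We may
discard the pairs with $l\ge2$ and the lower strata. We may also discard the
proper closed invariant set of differentials with more automorphisms than the
generic one. If $g\ge3$, the generic automorphism group is trivial, so each
remaining orbit gives one class. If $g=2$, it is generated by the central
hyperelliptic involution. The stabilizer of an axis is then Abelian, and each
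orbit gives two classes. \qed

\section{Appendix: Proof of Proposition~\ref{prop:net}}

The stabilizers of $\tN$ in $\Gamma_0$ and in $\Mod(S,\Sigma)$ are
commensurable. (In the quadratic case, $\iota$ lies in the finite normal subgroup
acting on $\tN$ by $\pm1$.) So we may assume that $\cH$ is an Abelian stratum.

\head{Step 1: local models.} A differential is determined up to scale by its
divisor. After labelling $\Sigma$, we can thus view $\cN/\C^*$ as a closed
algebraic subvariety of a moduli space of pointed curves. The Deligne--Mumford
compactification has a finite projective cover carrying a family of stable curves
\cite[2.24]{dJ}. Resolving singularities, we obtain a smooth projective variety
$\overline Y$ of dimension $h-1$ with a family of stable pointed curves. The
locus $Y$ of smooth fibers maps onto $\cN/\C^*$, and $\overline Y\setminus Y$ is
a simple normal crossings divisor.

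By compactness, it suffices to work in a small polydisc $\Delta$ about a point of
$\overline Y$. Choose coordinates $z_1,\dots,z_{h-1}$ in which
$\Delta^\circ=\Delta\cap Y=\{z_1\cdots z_k\ne0\}$. The tautological line bundle
on $Y$ is algebraic, so it extends to $\overline Y$. A local generator is a
relative differential $\omega$, meromorphic on the total space over $\Delta$,
with $\omega_z\in\cN$ for $z\in\Delta^\circ$.

Cover the central fiber by finitely many charts, so that each node and each
marked point lies in the closure of just one. Below, $z^A$ and $z^B$ are
monomials in $z_1,\dots,z_k$, and $U$ is holomorphic and bounded away from $0$
and $\infty$. At a smooth point there are coordinates $(z,p)$ with
\[
\omega=z^Ap^\nu U\,dp ,
\]
where $\nu=0$ unless $\{p=0\}$ is a marked point. At a node the total space is
$\{pq=z^B,\ |p|,|q|<c\}$ with $c<1$, and
\begin{equation}\label{eq:node}
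\omega=z^Ap^\nu U\,\frac{dp}p=-z^{A+\nu B}q^{-\nu}U\,\frac{dq}q,
\qquad \nu\in\mathbb Z .
\end{equation}
To justify \eqref{eq:node}, note that the fundamental group of the part of this
chart over $\Delta^\circ$ is free Abelian, with basis dual to the winding numbers
of $z_1,\dots,z_k,p$. After division by a monomial, the meromorphic function
$\omega/(dp/p)$ has a single valued logarithm there. It therefore has order zero
along every boundary component. The chart is a normal space, so this function is
a unit.

For each $i\le k$, some node has $B_i>0$. Call $i$ {\em steep} if $\nu B_i\ne0$
at some node, and {\em flat} otherwise. If $i$ is flat, then $A_i$ is the same in
all charts, by \eqref{eq:node} and the connectedness of the central fiber.
Dividing $\omega$ by a monomial, we assume that $A_i=0$ for every flat $i$.

\head{Step 2: the systole.} Suppose that $\omega_z$, rescaled to area one, has
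systole at least $e^{-D}$. We claim that
\begin{equation}\label{eq:range}
\log\frac1{|z_i|}\le D+O(1)\ \ (i\text{ steep}),\qquad
\log\frac1{|z_i|}=O(e^{2D})\ \ (i\text{ flat}).
\end{equation}
At a node, the circle $|p|=\xi$ has flat length $\approx|z^A|\xi^\nu$. By
stability it is essential and non-peripheral in the complement of $\Sigma$, so
its length is at least $\sys(\omega_z)$.

If $i$ is steep, take a node with $\nu B_i\ne0$. Exchanging $p$ and $q$ if
necessary, assume $\nu>0$. The annulus at this node has area $\approx|z^A|^2$,
and its innermost circles have length $O(|z^A||z_i|)$. This gives the first
bound. If $i$ is flat, take a node with $B_i>0$, so that $\nu=0$. The circles
have length $\approx|z^A|$, and the annulus has area
$\approx|z^A|^2\log(1/|z^B|)$. This gives the second bound.

\head{Step 3: derivatives of the periods.} For $i\le k$, put
$\partial=z_i\,\partial/\partial z_i$ and $\varepsilon=1/\log(1/|z_i|)$. For
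$i>k$, put $\partial=\partial/\partial z_i$, $\varepsilon=1$ and $A_i=B_i=0$. We
claim that the derivative $v=\partial[\omega_z]$ of the periods satisfies
\begin{equation}\label{eq:deriv}
\|v\|_{\omega_z}=O(1),\qquad\text{and}\qquad
\|v\|_{\omega_z}=O(\varepsilon)\ \text{ if $i$ is flat}.
\end{equation}
Lift the real flow of $\partial$ to the total space over $\Delta^\circ$,
preserving the marked points, and let $\dot\omega$ be the Lie derivative of
$\omega$, restricted to a fiber. Then $v(e)=\int_e\dot\omega$ for each saddle
connection $e$. So $\|v\|_{\omega_z}\le\sup|\dot\omega|/|\omega|$, and it is
enough to choose the lift well.

In a smooth chart, keep $p$ fixed. Then
$|\dot\omega-A_i\omega|=O(\varepsilon)|\omega|$, because $|z_i|\le\varepsilon$
for $i\le k$. At a node, let
\[
\dot p=B_i\psi p,\qquad \dot q=B_i(1-\psi)q,\qquad
\psi=\frac{\log|p|}{\log|z^B|}\in[0,1].
\]
If $B_i>0$, then $\psi|p|$ and $(1-\psi)|q|$ are $O(\varepsilon)$, and
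$|d\psi|\le\varepsilon|dp/p|$ along the fiber. So in all cases \eqref{eq:node}
gives
\[
|\dot\omega-(A_i+\nu B_i\psi)\omega|=O(\varepsilon)|\omega| .
\]
The overlaps of charts stay away from the nodes and marked points. On an overlap
with a node chart with $B_i>0$, either $\psi$ or $1-\psi$ is $O(\varepsilon)$.
Hence any two of our lifts differ by a vertical vector field of size
$O(\varepsilon)$. Gluing them with a fixed partition of unity adds only
$O(\varepsilon)|\omega|$ to $\dot\omega$. For flat $i$ we have $A_i=\nu B_i=0$
everywhere, and \eqref{eq:deriv} follows.

\head{Step 4: counting.} Mark the surfaces over the universal cover of
$\Delta^\circ$. By Baire's theorem and the identity theorem, the resulting
holomorphic map to $\tH$ lands in one translate of $\tN$, which we may take to be
$\tN$. By \eqref{eq:deriv}, this map is Lipschitz for the metric
\[
\sum_{i\text{ steep}}\frac{|dz_i|}{|z_i|}
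+\sum_{i\text{ flat}}\frac{|dz_i|}{|z_i|\log(1/|z_i|)}+\sum_{i>k}|dz_i| .
\]
By \eqref{eq:form}, it remains Lipschitz after rescaling to area one. In this
metric, the region \eqref{eq:range} with $0\le\arg z_i\le2\pi$ is covered by
$O(D^k)$ balls of any fixed small radius, since each $z_i$ with $i\le k$ needs
$O(D)$. Including rotations multiplies the count by a constant.

We have found $O(D^{h-1})$ balls of radius $r/2$ in $\tN_1$ whose images cover
$\{\sys\ge e^{-D}\}$ in $\cN_1$. Their images in $X$ cover the corresponding set
away from the preimage of $\cS$, which is nowhere dense. Replacing $D$ by $D+1$
and doubling the radii completes the proof. \qed

\end{document}
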